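\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}

\title{Limit distribution of the non-parametric maximum likelihood estimator in interval-censored Markov multi-state models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The non-parametric maximum likelihood estimator of a Markov multi-state model can be computed from interval-censored data, but its sampling distribution has not been available. We derive this distribution for visit schemes in which consecutive visits can be arbitrarily close. The uniform error is of order $n^{-1/3}$. At fixed times the transition probabilities converge at the faster rate $(n\log n)^{1/3}$, and the limit is an explicit linear combination of independent Chernoff variables. The cumulative intensities have independent Chernoff limits once half of their squared jumps is added, and their rate is optimal. The results hold for every transition graph, including graphs with loops if the total intensity is bounded. They yield confidence limits that require no resampling.
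\end{abstract}

\section{Introduction}

When the transitions of a Markov multi-state model are observed exactly up to right-censoring, the Nelson--Aalen and Aalen--Johansen estimators have a complete asymptotic theory and confidence limits are routine \cite{AJ}. In many cohort studies, however, the state of a subject is recorded only at visits. The transition times are then interval-censored, and even the path taken between two visits may be unknown.

Non-parametric maximum likelihood estimators (NPMLEs) for such data were first developed for particular models: survival \cite{Turnbull}, illness-death \cite{Frydman} and competing risks \cite{Hudgens}. Gu et al.\ \cite{Gu} and Gomon and Putter \cite{GP} gave EM algorithms for general models without loops. Gu et al.\ proved consistency of the cumulative intensities and asymptotic normality of regression coefficients, assuming that consecutive visits are separated by a fixed gap. A rate of $n^{1/3}$ is obtained in \cite{Guthesis}. Both Hudgens et al.\ \cite{Hudgens} and Gomon and Putter leave the limit distribution open. The latter also point out that the bootstrap is too expensive, so that the estimates come without confidence limits.

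Limit distributions are known in simpler settings. For the two-state model, Chernoff limits at rate $n^{1/3}$ hold with one visit \cite{GW} and with two separated visits \cite{G96}. For competing risks with one visit, the limit is a coupled system of convex minorants \cite{GMW}. If two visits can be arbitrarily close, Groeneboom conjectured a Chernoff limit at rate $(n\log n)^{1/3}$ for the two-state model \cite{GW}. This rate is minimax and is attained by a histogram estimator \cite{Birge,GK}. For the NPMLE, \cite{G25} reports the conjecture as open. Multi-state models add three difficulties. The log likelihood is not concave, the transitions are coupled through unobserved paths, and errors accumulate non-linearly through a product of non-commuting matrices.

In this article we obtain the joint limit distribution of the NPMLE for an arbitrary transition graph when visits are not separated. Section~\ref{sec:methods} describes the model, the data and the estimator. Section~\ref{sec:results} states the limit theorem, a matching lower bound and the resulting confidence limits. The article closes with a discussion of the assumptions. All proofs are in the appendices.

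\section{Methods}\label{sec:methods}

\subsection{Theory}

Let $X$ be a Markov process on $\{1,\dots,H\}$, with the study period scaled to $[0,1]$. Let $\mathcal V$ be the set of possible direct transitions. A transition $e=(g,h)\in\mathcal V$ has intensity $\alpha_e$ and cumulative intensity $A_e(t)=\int_0^t\alpha_e$. Let $\mathbf G_e$ be the matrix with entry $1$ at $(g,h)$, entry $-1$ at $(g,g)$ and zeros elsewhere. For a vector $w=(w_e)_{e\in\mathcal V}$ we write $\mathbf w=\sum_e w_e\mathbf G_e$. The transition probabilities are given by the product integral
\[
\bP(s,t)=\prod_{s<x\le t}\{\mathbf I+d\mathbf A(x)\}.
\]
\begin{itemize}
\item[(A1)] Every $\alpha_e$ is positive and Lipschitz on $[0,1]$.
\end{itemize}

\subsection{Data}

We observe $n$ independent and identically distributed subjects. A subject is seen at times $0=T_0<T_1<\dots\le1$, and the number of visits is bounded by a constant. Two consecutive visits form an \emph{observational interval} $(s,t]$, with state $a$ at $s$ and state $b$ at $t$. Visit times may depend on what was observed earlier.
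\begin{itemize}
\item[(A2)] Given the earlier visit times and states, and given that visit $j$ takes place at $T_j$, the state $X(T_j)$ has distribution $P_{X(T_{j-1}),\,\cdot}(T_{j-1},T_j)$.
\end{itemize}
Let $\nu_a(ds,dt)$ be the expected number of observational intervals per subject that start in state $a$ and have endpoints in $ds\times dt$. Let $\mu$ be Lebesgue measure on $[0,1]$ plus unit masses at $0$ and $1$.
\begin{itemize}
\item[(A3)] For each non-absorbing state $a$, the measure $\nu_a$ has a bounded density $q_a(s,t)$ with respect to $\mu\otimes\mu$. For some $\epsilon_0>0$, this density is Lipschitz and bounded away from zero on each of the three parts of $\{0<t-s\le\epsilon_0\}$ given by $0<s<t<1$, by $s=0$ and by $t=1$.
\end{itemize}
For $0<t<1$ we write $q_a(t)$ for the limit of the density at $(t,t)$.

As in Gu et al.\ \cite{Gu}, every non-absorbing state can occur at baseline, and a positive fraction of subjects is seen at the end of the study. In contrast to their conditions, short intervals occur. For example, (A3) holds if all non-absorbing states are possible at baseline, visits take place at the first $J\ge2$ points of an independent Poisson process that fall in $(0,1)$, and a random fraction of subjects has a closing visit at time $1$.

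\subsection{Estimator}\label{sec:estimator}

Let $\tau_1<\tau_2<\dots$ be the distinct positive visit times. Following \cite{GP}, the NPMLE $\widehat A$ maximises $\prod P_{ab}(s,t)$, the product over all observational intervals, over step functions with jumps $\alpha_e^k\ge0$ at the $\tau_k$. If the graph has no loops, the only constraint is $\sum_h\alpha_{gh}^k\le1$. If it has loops, we require $\sum_h\alpha^k_{gh}\le\frac12$ and $\sum_{e,k}\alpha_e^k\le\bar A$, where $\bar A$ is any constant exceeding $\sum_eA_e(1)$. The product integral of $\widehat A$ is denoted by $\widehat\bP$.

\begin{proposition}\label{p:cons}
Under (A1)--(A3), every choice of NPMLE satisfies $\sup_t|\widehat A(t)-A(t)|\to0$ in probability.
\end{proposition}

The upper constraints are therefore inactive with probability tending to one. We call $\widehat A$ a \emph{stationary point} if its likelihood is positive and the derivative of the log likelihood in each $\alpha_e^k$ is non-positive, and is zero whenever $\widehat\alpha_e^k>0$. The NPMLE is then a stationary point with probability tending to one.

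We also use the corrected cumulative intensities
\begin{equation}\label{eq:corr}
\widetilde A_e(t)=\sum_{\tau_k\le t}\Big\{\widehat\alpha_e^k+\tfrac12(\widehat\alpha_e^k)^2\Big\}.
\end{equation}
In the two-state model, $\widetilde A$ agrees to second order with minus the logarithm of the estimated survival function.

\section{Asymptotic distribution}\label{sec:results}

\subsection{Main results}

Put $\delta=(n\log n)^{-1/3}$. Chernoff's distribution is the law of $\arg\min_v\{\mathbb W(v)+v^2\}$, where $\mathbb W$ is standard two-sided Brownian motion. Let $Z_e(t)$ be independent variables with this law, one for each transition and time considered. For $e=(g,h)$ define
\[
\Xi_e(t)=\left(\frac{6\,\alpha_e(t)^2}{q_g(t)}\right)^{1/3}Z_e(t)\quad(0<t<1),\qquad \Xi_e(0)=\Xi_e(1)=0.
\]

\begin{theorem}\label{t:main}
Assume (A1)--(A3). Let $\widehat A$ be the NPMLE, or any other uniformly consistent sequence of stationary points.
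\begin{enumerate}
\item[(i)] There is a constant $C$ such that, with probability tending to one,
\[
\sup_t|\widehat A(t)-A(t)|+\sup_{s<t}|\widehat\bP(s,t)-\bP(s,t)|\le Cn^{-1/3}.
\]
\item[(ii)] Jointly for all transitions and any finite set of times in $[0,1]$,
\begin{align*}
(n\log n)^{1/3}\{\widetilde A_e(t)-A_e(t)\}&\xrightarrow{d}\Xi_e(t),\\
(n\log n)^{1/3}\{\widehat\bP(s,t)-\bP(s,t)\}&\xrightarrow{d}\bP(s,t)\,\boldsymbol\Xi(t)-\boldsymbol\Xi(s)\,\bP(s,t).
\end{align*}
\item[(iii)] $\sup_t|\widetilde A(t)-\widehat A(t)|=O_P(\delta)$. In particular $\widehat A_e(t)-A_e(t)=O_P(\delta)$ for fixed $t$.
\end{enumerate}
\end{theorem}

The transition probabilities in (ii) need no correction. The pointwise rate cannot be improved by any estimator.

\begin{proposition}\label{p:lower}
Fix $e$ and $t\in(0,1)$, and keep the visit mechanism and the initial distribution fixed. There are $c>0$ and alternatives $A^{(n)}$, with intensities between $\alpha/2$ and $3\alpha/2$, with the following property. For large $n$, every estimator of $A_e(t)$ has error at least $c\delta$ with probability at least $c$, under either $A$ or $A^{(n)}$.
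\end{proposition}

\subsection{Confidence limits}

Fix $t\in(0,1)$ and take $b_n\to0$ with $n^{1/3}b_n\to\infty$. Put $\widehat\alpha_e(t)=\{\widetilde A_e(t+b_n)-\widetilde A_e(t-b_n)\}/(2b_n)$. Let $nb_n^2\,\widehat q_g(t)$ be the number of observational intervals that start in state $g$ during $[t-b_n,t)$ and end during $(t,t+b_n]$. The first estimator is consistent by Theorem~\ref{t:main}(i), and the second by Chebyshev's inequality. This gives the following result.

\begin{corollary}
If $z$ is the $1-p/2$ quantile of Chernoff's distribution, the interval
\[
\widetilde A_e(t)\pm z\left(\frac{6\,\widehat\alpha_e(t)^2}{\widehat q_g(t)\,n\log n}\right)^{1/3}
\]
has asymptotic coverage $1-p$. For $p=0.05$, $z\approx0.998$ \cite{GW01}.
\end{corollary}

Limits for transition probabilities follow by inserting the same estimates in Theorem~\ref{t:main}(ii). The model has to be fitted only once.

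\subsection{Examples}

In the illness-death model, the scaled errors of $\widehat P_{12}(0,t)$ and $\widehat P_{13}(0,t)$ converge to
\[
P_{11}(0,t)\Xi_{12}(t)-P_{12}(0,t)\Xi_{23}(t)\quad\text{and}\quad P_{11}(0,t)\Xi_{13}(t)+P_{12}(0,t)\Xi_{23}(t).
\]
With competing risks, the limits of the cumulative incidences are independent across causes. This differs from the case of a single visit \cite{GMW}.

In the two-state model, let $F$ and $f$ be the distribution function and density of the event time. If visits are independent of $X$ and pairs of consecutive visits have density $h$, then $q_1(t)=h(t,t)\{1-F(t)\}$. The limit for $\widehat F(t)$ becomes $2\{\frac34f(t)^2/h(t,t)\}^{1/3}Z$. This is the law conjectured by Groeneboom, although our scheme differs from his by the closing visit.

\subsection{Outline of the proof}

An interval of length $\ell$ that starts in $g$ carries information about $1/(\alpha_e\ell)$ on the increment of $A_e$. Integration over $\ell$ gives a local information that grows like $\log n$, while the information shared by different transitions stays bounded. Near a given time, each $\widetilde A_e$ therefore behaves as a separate isotonic regression. That regression is centred at a weighted average $\bar u_e$ of the errors $u_e=\widetilde A_e-A_e$ at all other times (Appendix~\ref{app:local}).

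The main task is to show that $\bar u_e=o_P(\delta)$. A maximum principle and an inversion of the information operator bound $\bar u$ in terms of the signed areas $\int u_{e'}\,du_e$, $e\ne e'$ (Appendix~\ref{app:avg}). These areas could be as large as the errors themselves. They turn out to be negligible because the local limits are independent (Appendix~\ref{app:main}). The corresponding terms with $e=e'$ do not cancel in this way, and correction \eqref{eq:corr} removes them.

The logarithmic information and the localisation through optimality conditions come from Groeneboom's work \cite{GW,G96}. So does the idea of controlling distant errors through an integral equation \cite{G96,GG}.

\section{Discussion}

We have derived the joint limit distribution of the NPMLE in interval-censored Markov multi-state models with non-separated visits. The limit depends on the visit scheme only through the frequency $q_g(t)$ of short intervals. Loops were excluded in \cite{Gu,GP}. Under our conditions, a bound on the total intensity is enough to give the same theory with loops. The theorem applies to every consistent stationary point, but it does not guarantee that an EM algorithm finds one.

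The local information exceeds the neglected terms only by a factor $\log n$, so the approach to the limit may be slow. In the two-state simulations of \cite{G25}, the conjectured limit is not yet visible at $n=10\,000$. We have not studied finite-sample coverage.

Exactly observed transitions, cohorts in which all subjects start in the same state out of several non-absorbing ones, and studies without a closing visit are not covered. We also do not determine the limit of the uncorrected $\widehat A_e(t)$.

\begin{thebibliography}{99}
\bibitem{AJ} O.~O. Aalen and S.~Johansen. An empirical transition matrix for non-homogeneous Markov chains based on censored observations. \emph{Scand J Stat}, 5:141--150, 1978.
\bibitem{Turnbull} B.~W. Turnbull. The empirical distribution function with arbitrarily grouped, censored and truncated data. \emph{J R Stat Soc B}, 38:290--295, 1976.
\bibitem{Frydman} H.~Frydman. Nonparametric estimation of a Markov `illness-death' process from interval-censored observations, with application to diabetes survival data. \emph{Biometrika}, 82:773--789, 1995.
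\bibitem{Hudgens} M.~G. Hudgens, G.~A. Satten and I.~M. Longini. Nonparametric maximum likelihood estimation for competing risks survival data subject to interval censoring and truncation. \emph{Biometrics}, 57:74--80, 2001.
\bibitem{Gu} Y.~Gu, D.~Zeng, G.~Heiss and D.~Y. Lin. Maximum likelihood estimation for semiparametric regression models with interval-censored multistate data. \emph{Biometrika}, 111:971--988, 2024.
\bibitem{GP} D.~Gomon and H.~Putter. Non-parametric estimation of transition intensities in interval censored Markov multi-state models without loops. arXiv:2409.07176, 2024.
\bibitem{Guthesis} Y.~Gu. \emph{Statistical methods for analyzing interval-censored multi-state data}. PhD thesis, University of North Carolina at Chapel Hill, 2023.
\bibitem{GW} P.~Groeneboom and J.~A. Wellner. \emph{Information Bounds and Nonparametric Maximum Likelihood Estimation}. Birkh\"auser, 1992.
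\bibitem{G96} P.~Groeneboom. Lectures on inverse problems. In \emph{Lectures on Probability Theory and Statistics (Saint-Flour XXIV)}. Springer, 1996.
\bibitem{GMW} P.~Groeneboom, M.~H. Maathuis and J.~A. Wellner. Current status data with competing risks: limiting distribution of the MLE. \emph{Ann Stat}, 36:1064--1089, 2008.
\bibitem{Birge} L.~Birg\'e. Interval censoring: a nonasymptotic point of view. \emph{Math Methods Stat}, 8:285--298, 1999.
\bibitem{GK} P.~Groeneboom and T.~Ketelaars. Estimators for the interval censoring problem. \emph{Electron J Stat}, 5:1797--1845, 2011.
\bibitem{G25} P.~Groeneboom. Nonparametric least squares estimators for interval censoring. arXiv:2511.01103, 2025.
\bibitem{GW01} P.~Groeneboom and J.~A. Wellner. Computing Chernoff's distribution. \emph{J Comput Graph Stat}, 10:388--400, 2001.
\bibitem{GG} R.~Geskus and P.~Groeneboom. Asymptotically optimal estimation of smooth functionals for interval censoring, case 2. \emph{Ann Stat}, 27:627--674, 1999.
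\bibitem{GJ} R.~D. Gill and S.~Johansen. A survey of product-integration with a view toward application in survival analysis. \emph{Ann Stat}, 18:1501--1555, 1990.
\bibitem{vdG} S.~van de Geer. Hellinger-consistency of certain nonparametric maximum likelihood estimators. \emph{Ann Stat}, 21:14--44, 1993.
\end{thebibliography}

\appendix

\section{Derivations for the score}

\subsection{Notation}

The constants $c,C>0$ depend only on the model and the visit scheme, and may change from line to line. We write
\[
u=\widetilde A-A,\quad B=\widetilde A-\widehat A,\quad \widehat A_+=\sum_e\widehat A_e,\quad I=(s,t],\quad \ell=t-s,\quad w(I)=w(t)-w(s).
\]
Let $d=d(a,b)$ be the smallest number of transitions leading from $a$ to $b$. Observational intervals that start in an absorbing state carry no information and are ignored, and only pairs with $d<\infty$ occur. Transition probabilities without arguments refer to $(s,t)$, and $P_e=P_{gh}$ for $e=(g,h)$.

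By (A1), $P_{ab}\asymp\ell^d$ and $P_e=\alpha_e(s)\ell\{1+O(\ell)\}$. By (A3) there are functions $p_e$ on $[0,1]$, bounded away from zero and infinity, such that
\begin{equation}\label{eq:p}
\frac{q_g(s,t)}{P_e}=\frac{p_e(s)p_e(t)}{\ell}+O(1).
\end{equation}
On $(0,1)$, $p_e=(q_g/\alpha_e)^{1/2}$ is Lipschitz. The values $p_e(0)$ and $p_e(1)$ are chosen to match the parts $s=0$ and $t=1$. Put $\mu_e=p_e\mu$.

For a function $f(s,t,a,b)$, let $n\PP_nf$ be its sum over all observational intervals, and put $\PP f=\sum_{a,b}\int fP_{ab}\,d\nu_a$. We write $\PP[f;E]$ for $\PP(f\one_E)$. The measure $\overline\PP$ with density $\ell^d$ with respect to $\mu\otimes\mu$ satisfies $\PP\le C\overline\PP$. We call $f$ \emph{centred} if $\sum_bP_{ab}f=0$.

\subsection{Perturbation of the product integral}

Define the derivative of the product integral and the largest signed area by
\begin{align*}
\dot\bP[w](s,t)&=\bP(s,t)\mathbf w(t)-\mathbf w(s)\bP(s,t)+\int_s^t\bP(s,x)(\mathbf w\boldsymbol\alpha-\boldsymbol\alpha\mathbf w)(x)\bP(x,t)\,dx,\\
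S&=\max_{e\ne e'}\sup_t\Big|\int_{(0,t]}u_{e'}(x)\,du_e(x)\Big|.
\end{align*}

\begin{proposition}\label{p:pert}
Let $\widehat A$ be any non-decreasing step function with $\sup|u|\le\eta$, where $\eta$ is small. Put $\bar\ell=\ell+\eta$ and $U=|u(s)|+|u(t)|+\bar\ell^{-1}(\int_I|u|+\eta^2)$, so that $U\le C\eta$. Then $B_e(I)\le C(\int_I|u|+\eta^2)$ and
\begin{gather}
\widehat P_{ab}\le C\bar\ell^{\,d},\qquad|\widehat P_{ab}-P_{ab}|\le CU\bar\ell^{\,(d-1)_+},\qquad\widehat P_e-P_e=u_e(I)+O(\bar\ell U),\label{eq:pert}\\
\widehat\bP-\bP=\dot\bP[u]+O(\eta^2+S).\label{eq:lin}
\end{gather}
\end{proposition}

\begin{proof}
We have $\widehat A_+(I)\le C\bar\ell$ and $\widehat P_{ab}\le\sum_{j\ge d}\widehat A_+(I)^j/j!$. This gives the first bound in \eqref{eq:pert}.

On $\mathbb R^{\mathcal V}$, let $\varphi(v)=\sum_ev_e|v_e|+|\mathcal V|^{-1/2}|v|\sum_ev_e$. Its partial derivatives lie between $|\mathcal V|^{-1/2}|v|$ and $C|v|$. The jumps of $u$ are non-negative in each coordinate, and $du=-\alpha\,dx$ between jumps. So a jump of $u$ at $x$ raises $\varphi(u)$ by at least $c\{|u(x)|+|u(x-)|\}\sum_e\Delta\widetilde A_e(x)$. Since $|\varphi(u)|\le C\eta^2$,
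\begin{equation}\label{eq:tv}
\sum_e\int_I\{|u(x)|+|u(x-)|\}\,d\widetilde A_e(x)\le C\Big(\int_I|u|+\eta^2\Big).
\end{equation}
As $\Delta\widehat A_e\le\Delta\widetilde A_e\le|u|+|u_-|$, this also bounds $B_e(I)$.

Duhamel's equation \cite{GJ} states that $\widehat\bP-\bP=\int_I\widehat\bP(s,x-)\,d(\widehat{\mathbf A}-\mathbf A)(x)\,\bP(x,t)$. Insert $\widehat A-A=u-B$ and integrate the $u$ term by parts:
\begin{equation}\label{eq:duh}
\widehat\bP-\bP=\widehat\bP\,\mathbf u(t)-\mathbf u(s)\bP+\int_I\widehat\bP(s,x-)\big[\mathbf u\boldsymbol\alpha\,dx-d\widehat{\mathbf A}\,\mathbf u-d\mathbf B\big]\bP(x,t).
\end{equation}
The matrix $\mathbf u$ has entries only at distance at most one. The bracket has entries only at distance at most two, and by \eqref{eq:tv} its total variation is at most $C\bar\ell U$. Entry $(a,b)$ of the integral is thus $O(\bar\ell^{\,(d-2)_++1}U)$, and the rest of \eqref{eq:pert} follows.

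Replacing $\widehat\bP$ by $\bP$ on the right of \eqref{eq:duh} costs $O(\eta^2)$. The bracket equals
\[
(\mathbf u\boldsymbol\alpha-\boldsymbol\alpha\mathbf u)\,dx-(d\mathbf u\,\mathbf u+d\mathbf B)+d\mathbf B\,\mathbf u,
\]
and the last term has total variation $O(\eta^2)$. We have $\mathbf G_e^2=-\mathbf G_e$ and
\[
\int_{(0,t]}u_e\,du_e=\tfrac12u_e(t)^2+\tfrac12\sum_{x\le t}\{\Delta\widetilde A_e(x)\}^2=B_e(t)+O(\eta^2).
\]
Hence the primitive of $d\mathbf u\,\mathbf u+d\mathbf B$ is $O(S+\eta^2)$. One more integration by parts gives \eqref{eq:lin}.
\end{proof}

\subsection{Bounds for a single interval}

From here until Appendix~\ref{app:cons}, $\eta$ is deterministic and $n^{-1/3}\le\eta\le\eta_*$, where $\eta_*$ is a sufficiently small constant. We assume $\sup|u|\le\eta$. Put
\[
L=\log(1/\eta),\quad\gamma=16H+8,\quad\ell_0=C_1\eta,\quad\ell_1=\eta L^{4\gamma+1},\quad\ell_2=L^{-8}.
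\]
Let $C_2=4/\min_{e,t}\alpha_e(t)$. Choose $C_1>2C_2$ so large that $|\widehat P_{ab}/P_{ab}-1|\le\frac12$ whenever $\ell\ge\ell_0$. Intervals with $\ell<\ell_0$ are called \emph{short}.

Fix $e=(g,h)$. The score of an interval for a jump at $x$ is
\[
\psi_x=\one\{x\in I\}\frac{[\widehat\bP(s,x-)\mathbf G_e\widehat\bP(x,t)]_{ab}}{\widehat P_{ab}}.
\]
With $D(x)=\PP_n\psi_x$, stationarity reads
\begin{equation}\label{eq:kkt}
D(x)\le0\text{ at all positive visit times},\qquad D(x)=0\text{ at the jumps of }\widehat A_e.
\end{equation}
Let $\chi=\one\{(a,b)=e\}$ and $\beta=\ell^{-\min(d,2)}$, so that $\beta P_{ab}\le C$. For $x\in I$ write
\[
\psi_x=m+R_x,\qquad m=\chi/\widehat P_e-\one\{a=g\}.
\]
A superscript $0$ means that $\widehat\bP$ is replaced by $\bP$. The functions $m^0$, $R^0_x$ and $\psi^0_x$ are centred, and $R_x^0$ extends continuously to $x=s$.

\begin{proposition}\label{p:score}
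Let $\ell\ge\ell_0$.
\begin{enumerate}
\item[(a)] $|R_x|+|R_x^0|\le C\ell\beta$ and $|m-m^0|\le C\chi\eta/\ell^2$. If $|x-x'|\le2C_2\eta$, then $|R_x-R^0_{x'}|\le C\eta\beta$.
\item[(b)] For $x\in I$, both $\sum_bP_{ab}m$ and $\sum_bP_{ab}\psi_x$ equal $-\one\{a=g\}u_e(I)/P_e+O(U+\eta^2/\ell^2)$.
\item[(c)] Let $s\le x_0<x<y\le y_0\le t$ and $\rho=y_0-x_0+\eta$. We also allow $x=x_0>s$ if this is not a jump point. Then
\[
|\psi_y-\psi_x|\le C\rho\beta,\qquad\psi_y-\psi_x=f^0+O(\rho\eta\beta/\ell).
\]
Here $f^0$ is a linear combination of at most $H^2$ deterministic centred functions that depend on $x_0,y_0$ but not otherwise on $x,y$. These functions are bounded by $C\rho\beta$. The coefficients are bounded by $C$ and do not depend on $(s,t,a,b)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The numerator of $\psi_x$ is $\widehat P_{ag}(s,x-)\{\widehat P_{hb}(x,t)-\widehat P_{gb}(x,t)\}$. It equals $-\one\{a=g\}+O(\ell)$ if $d=0$, equals $\chi+O(\ell)$ if $d=1$, and is $O(\ell^{d-1})$ if $d\ge2$. By \eqref{eq:pert}, removing the hats and moving $x$ to $x'$ changes it by $O(\eta\ell^{(d-2)_+})$. The denominator changes by $O(\eta\ell^{(d-1)_+})$. This gives (a).

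The claim for $m$ in (b) follows from \eqref{eq:pert}. Since $\sum_b\widehat P_{ab}R_x=0$, we have $\sum_bP_{ab}R_x=\sum_b(P_{ab}-\widehat P_{ab})R_x=O(U)$.

For (c), put $\Lambda_x=\widehat\bP(x_0,x-)\mathbf G_e\widehat\bP(x,y_0)$ and $\Lambda=\Lambda_y-\Lambda_x$. Then
\[
\psi_y-\psi_x=[\widehat\bP(s,x_0)\Lambda\widehat\bP(y_0,t)]_{ab}/\widehat P_{ab}.
\]
The rows of $\Lambda$ sum to zero, so $\Lambda=\sum_{a'\ne b'}\Lambda_{a'b'}\mathbf G_{a'b'}$, where $\mathbf G_{a'b'}$ is defined like $\mathbf G_e$. With $d'=d(a',b')$, we have $|\Lambda_{a'b'}|\le C\rho^{\max(1,d'-1)}$, and $\Lambda_{a'b'}=0$ if $d'=\infty$. Moreover
\[
[\widehat\bP(s,x_0)\mathbf G_{a'b'}\widehat\bP(y_0,t)]_{ab}=O(\ell^{(d-d')_+}).
\]
As $\rho\le C\ell$, each term of $\psi_y-\psi_x$ is $O(\rho\beta)$. Define $f^0$ by removing all hats outside $\Lambda$. By \eqref{eq:pert} this changes each term by $O(\rho\beta\eta/\ell)$.
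\end{proof}

\subsection{Empirical bounds}

For a bounded deterministic $f$ and $z\ge1$, with probability at least $1-Ce^{-z}$,
\begin{equation}\label{eq:bern}
\sup_J|(\PP_n-\PP)[f;s\in J]|\le C\Big(\sqrt{z\,\PP f^2/n}+z\sup|f|/n\Big).
\end{equation}
The supremum is over intervals $J$, and the same holds with $t\in J$. To see this, treat the $j$th intervals of the subjects separately for each $j$. Symmetrise, sort by $s$, and apply L\'evy's inequality given the data, followed by Bernstein's bound on the moment generating function.

Fix a dyadic grid with mesh between $1/(2n)$ and $1/n$. Let $\Omega_\eta$ be the event on which all of the following hold.
\begin{itemize}
\item $\widehat A$ is a stationary point and $\sup|u|\le\eta$.
\item Every subinterval of $[0,1]$ of length $n^{-1/2}$ contains a visit time.
\item Every application of \eqref{eq:bern} below is valid with $z=10\log n$, for all grid points, boxes and cells involved.
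\end{itemize}
There are $O(n^2)$ such applications, each to a deterministic function. So the last two requirements fail with probability at most $n^{-2}$ for large $n$. All arguments below take place on $\Omega_\eta$. We often use
\begin{equation}\label{eq:logn}
\log n=3L+\log(n\eta^3)\le3Ln\eta^3.
\end{equation}

We write $\cO(M)$ for a quantity whose modulus is bounded on $\Omega_\eta$ by a variable that exceeds $C\{M+z/(n\eta)\}$ with probability at most $Ce^{-z}$, for every $z\ge1$. By \eqref{eq:bern},
\begin{equation}\label{eq:rule}
|f|\le C/\eta\ \Longrightarrow\ \PP_n|f|=\cO(\PP|f|),\quad\text{and also }\PP_n[f;s\in J]=\cO(\eta\,\PP f^2)\text{ if $f$ is centred},
\end{equation}
uniformly in $J$, and likewise for $t\in J$. At grid points, \eqref{eq:logn} shows that $\cO(M)$ is at most $C(M+\eta^2L)$ on $\Omega_\eta$.

The next result handles data-dependent functions. Divide $(0,1)$ into equal segments of length between $\eta$ and $2\eta$, and each segment into $\lceil L^\gamma\rceil$ equal pieces. The points $0$ and $1$ each count as a segment and as a piece. For fixed $(a,b)$, a product of two segments is a \emph{square}, and a product of two pieces is a \emph{box}. Let $V$ be the sum of Lebesgue measure and $d\widehat A_+$.

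\begin{proposition}\label{p:box}
Let $f$ vanish outside a region that is bounded by a fixed number of lines parallel to the axes or the diagonal, and on which $\min(\ell,\ell^d)\ge\ell_1$. Let $F$ vary by at most a constant factor on each square meeting the region. Suppose that $|f|\le\eta F$, and that $f$ oscillates by at most $F\{V(J_1)+V(J_2)\}$ on each box $J_1\times J_2$ inside the region. Then
\[
|(\PP_n-\PP)f|\le C\eta L^{-\gamma}\,\overline\PP F,
\]
where $F$ is integrated over the squares that meet the region.
\end{proposition}

\begin{proof}
Each relevant box $E$ has $n\overline\PP E\ge cn\eta^2L^{-2\gamma}\ell_1\ge cL^{2\gamma}\log n$, by \eqref{eq:logn}. So \eqref{eq:bern} gives $|(\PP_n-\PP)E|\le CL^{-\gamma}\overline\PP E$. A box inside the region therefore contributes at most $CF\,\overline\PP E\,\{\eta L^{-\gamma}+V(J_1)+V(J_2)\}$.

Within a square, the masses $\overline\PP E$ are comparable. The average of $V(J_1)+V(J_2)$ over the square is at most $C\eta L^{-\gamma}$, since a segment has $V$-mass at most $C\eta$. (There is no oscillation in a coordinate that is fixed at $0$ or $1$.) Boxes cut by the boundary form a fraction $O(L^{-\gamma})$ of a square, and each contributes at most $C\eta F\,\overline\PP E$.
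\end{proof}

\section{Local behaviour of the estimator}\label{app:local}

\subsection{Expansion of the optimality conditions}

Let $\omega(t)=\min(t,1-t)$, and let $\omega_0$ be $L^{-7}$ rounded to the grid. The \emph{bulk} is $\{\omega\ge\omega_0\}$, and its complement consists of two \emph{boundary zones}. On $\{\omega\ge\omega_0/2\}$ define
\[
K(t)=p_e(t)\int_{|s-t|\ge\ell_1}\frac{\mu_e(ds)}{|s-t|},\qquad\bar u_e(t)=\frac{p_e(t)}{K(t)}\int_{|s-t|\ge\ell_1}\frac{u_e(s)}{|s-t|}\,\mu_e(ds).
\]
Then $K\asymp L+1/\omega\le CL^7$. The function $K$ has Lipschitz constant at most $C/\ell_1$. The functions $K\bar u_e$ and $\bar u_e$ have Lipschitz constant at most $C\eta/\ell_1$.

Write $\psi_x=\psi_x^+-\psi_x^-$, where for $x\in I$
\[
\psi_x^+=\widehat P_{ag}(s,x-)\widehat P_{hb}(x,t)/\widehat P_{ab}\ge0,\qquad0\le\psi_x^-\le2.
\]
Call an interval \emph{anchored} if $s=0$ or $t=1$. Call a short interval \emph{exceptional} if $d\ge2$, or if $d=1$ and it is not anchored. Put
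\[
D^+(x)=\PP_n[\psi_x^+;\text{exceptional}],\qquad D^\circ(x)=\PP_n[\psi_x;\ell\ge\ell_0],\qquad W(x)=\PP_n[m^0;x\in I,\ell\ge\ell_1].
\]
The \emph{window} at $t_0$ is $\cN=(x_0,y_0]=(t_0-C_2\eta,t_0+C_2\eta]\cap(0,1]$. Below, the $\cO$ terms are uniform in $x,y\in\cN$, and $\iota=\one\{y\in I\}-\one\{x\in I\}$.

\begin{proposition}\label{p:exp}
\begin{enumerate}
\item[(a)] For every $t_0$, $\int_\cN D^+\,d\widetilde A_e=\eta\,\cO(\eta^2)$.
\item[(b)] If $t_0$ is in the bulk, then $D-D^+-D^\circ=\cO(\eta^2)$ on $\cN$, and
\[
D^\circ(y)-D^\circ(x)=K(t_0)\int_x^y\{u_e(v)-\bar u_e(t_0)\}\,dv+W(y)-W(x)+\cO(\eta^2\log L).
\]
\item[(c)] If $t_0\le\omega_0$ is a grid point and $x<y$ are visit times in $\cN$, then
\[
(D-D^+)(y)-(D-D^+)(x)=\PP_n[\iota m;s=0]+O(\eta^2L).
\]
For $t_0\ge1-\omega_0$ the same holds with $t=1$ in place of $s=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The integral $\int\psi_x^+\,d\widehat A_e(x)$ is the expected number of $e$-jumps in $I$ under $\widehat A$, given the states $a$ and $b$. We show that it is bounded for short intervals.

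Let $\Sigma$ be the sum, over all self-avoiding timed paths from $a$ to $b$, of the product of their jump probabilities. Then $\widehat P_{ab}\ge(1-C\eta)\Sigma$. Erasing the loops of any path leaves a self-avoiding path with fewer than $H$ jumps. All choices of $j$ further jumps have total weight at most $(C\eta)^j/j!$. The expected number of jumps is thus at most $\sum_j(H+j)(C\eta)^j/\{j!(1-C\eta)\}\le C$.

The exceptional intervals meeting $\cN$ have $\PP$-mass at most $C\eta^3$. Apply \eqref{eq:rule} to $1/\eta$ times their indicator, and use $d\widetilde A_e\le2\,d\widehat A_e$.

\emph{Intervals with $\ell\ge\ell_0$.} We claim that for every $t_0$
\begin{equation}\label{eq:long}
D^\circ(y)-D^\circ(x)=\PP_n[\iota m;\ell\ge\ell_0]+\cO\Big(\eta^2\log\frac1{\omega(t_0)+\eta}\Big).
\end{equation}
An interval that meets $\cN$ either covers it or has exactly one endpoint $x'$ in $(x_0,y_0)$. The second type has $\mu\otimes\mu$-measure at most $C\eta$. On it, Proposition~\ref{p:score}(a) gives $\psi_y-\psi_x=\iota(m+R^0_{x'})+O(\eta\beta)$. Since $\sum_bP_{ab}(R^0_{x'})^2\le C$, rule \eqref{eq:rule} shows that the terms other than $\iota m$ contribute $\cO(\eta^2)$.

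For covering intervals use Proposition~\ref{p:score}(c) with $\rho\asymp\eta$. The centred functions have second moment at most $C\eta^2\iint\ell^{-2}\le C\eta$, so they contribute $\cO(\eta^2)$. The remainder has mean at most $C\eta^2\iint\ell^{-1}\le C\eta^2\log\{1/(\omega(t_0)+\eta)\}$. These integrals are with respect to $\mu\otimes\mu$, over covering intervals with $\ell\ge\ell_0$. All functions involved are bounded by $C/\eta$. This proves \eqref{eq:long}.

\emph{Short intervals that are exceptional or not anchored.} Those meeting $\cN$ have $\PP$-mass at most $C\eta^2$. Apart from the terms in $D^+$, their scores are bounded. So they contribute $\cO(\eta^2)$ to $D-D^+$. In the bulk there are no other short intervals, which gives the first claim of (b).

(b) Split $m=m^0+(m-m^0)$ in \eqref{eq:long}. On $\ell_0\le\ell<\ell_1$ both parts contribute $\cO(\eta^2\log L)$, by \eqref{eq:rule}. On $\ell\ge\ell_1$ the first part gives $W(y)-W(x)$. For the second part, Proposition~\ref{p:box} with $F=C\chi\ell^{-2}$ replaces $\PP_n$ by $\PP$ at a cost of $C\eta^2L^{7-\gamma}$. By Proposition~\ref{p:score}(b) and \eqref{eq:p},
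\[
\PP[\iota(m-m^0);\ell\ge\ell_1]=\int_x^yK(v)\{u_e(v)-\bar u_e(v)\}\,dv+O(\eta^2).
\]
Freezing $K$ and $K\bar u_e$ at $t_0$ costs $O(\eta^3/\ell_1)$.

(c) By \eqref{eq:rule}, the intervals with $s>0$ contribute $O(\eta^2L)$ to the main term of \eqref{eq:long}. It remains to treat the short anchored intervals with $d\le1$. Those with $d=0$ have $\PP_n$-mass $O(\eta)$ and satisfy $\psi_x=m+O(\eta)$ for $x\in I$. Those with $d=1$ have mass $O(\eta^2L)$ and satisfy $\psi_x=m+O(1+\eta/\widehat P_{ab})$. It therefore suffices to prove, for every transition $e$ and visit time $x\in\cN$, that
\begin{equation}\label{eq:self}
\PP_n[\chi/\widehat P_e;\text{short},\,x\in I]\le C\eta L.
\end{equation}
Proposition~\ref{p:score}(a) and \eqref{eq:rule} give $|D^\circ(y_0)|\le C\eta L$. They also give $\PP_n|\iota m|\one\{\ell\ge\ell_0\}\le C\eta$, so \eqref{eq:long} extends the bound on $D^\circ$ to all of $\cN$. On short intervals containing $x$ we have $\psi_x\ge\chi/(2\widehat P_e)-2$, and these intervals have mass $O(\eta)$. Now $D(x)\le0$ yields \eqref{eq:self}. The argument at the right boundary is the same.
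\end{proof}

\subsection{Error bounds}

\begin{proposition}\label{p:loc}
\begin{enumerate}
\item[(a)] For $t_0$ in the bulk and $z\ge1$,
\[
\Pr\Big(\Omega_\eta,\ |u_e(t_0)-\bar u_e(t_0)|^3>C\,\frac{\eta^3+z/n}{L}\Big)\le Ce^{-z}.
\]
On $\Omega_\eta$, the bound with $z=10\log n$ holds throughout the bulk.
\item[(b)] On $\Omega_\eta$, $|u_e(t)|\le2\eta/L$ for $t\le\omega_0$, and $|u_e(t)-u_e(1)|\le2\eta/L$ for $t\ge1-\omega_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let the reference level $u^*$ be $\bar u_e(t_0)$ in case (a), and $u_e(0)=0$ or $u_e(1)$ in case (b). Suppose that $\pm\{u_e(t_0)-u^*\}\ge\theta$, with $n^{-2/5}\le\theta\le2\eta$. We first find visit times $x\le t_0\le y$ in $\cN$ such that $y-x\ge c\theta$ and
\begin{gather}
\pm\{u_e(v)-u^*\}\ge\theta/2+c|v-t_0|\quad\text{for }x\le v<y,\label{eq:sel1}\\
\pm\{(D-D^+)(y)-(D-D^+)(x)\}\le\frac4\theta\int_\cN D^+\,d\widetilde A_e.\label{eq:sel2}
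\end{gather}
For the sign $+$, consider the jump points $x\le t_0$ with $\widetilde A_e(x)\ge\widetilde A_e(t_0)-\theta/4$. They lie in $\cN$ and carry mass at least $\theta/4$. Choose the one with the smallest $D^+(x)$. Let $y$ be a visit time in $[t_0+c\theta,t_0+2c\theta]$. Monotonicity of $\widetilde A_e$ gives \eqref{eq:sel1}. The relations $D(x)=0\ge D(y)$ and $D^+(y)\ge0$ give \eqref{eq:sel2}.

For the sign $-$, choose $y$ in the same way among the jump points $y>t_0$ with $\widetilde A_e(y-)\le\widetilde A_e(t_0)+\theta/4$. Let $x$ be a visit time in $[t_0-2c\theta,t_0-c\theta]$.

These choices are also possible near the boundary. If $u^*=0$, the sign $+$ forces $\widetilde A_e(t_0)\ge\theta$, and the sign $-$ forces $t_0\ge\theta/\max\alpha_e$. The situation at $1$ is symmetric.

(a) Put $\theta=|u_e(t_0)-\bar u_e(t_0)|$, $K=K(t_0)$ and $\rho_*=\{z/(nK)\}^{1/3}$. We may assume that $\theta$ exceeds a large multiple of $\rho_*$, since otherwise the bound holds. Then $\rho_*\le2\eta$ and $\theta\ge n^{-2/5}$.

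Apply \eqref{eq:bern}, with $2^jz$ in place of $z$, to the terms of $W$ with an endpoint within $2^j\rho_*$ of $t_0$. These terms are bounded by $C/\ell_1$ and have second moment at most $CK2^j\rho_*$. Outside probability $Ce^{-z}$ we obtain
\[
\sup_{|v-t_0|\le\rho}|W(v)-W(t_0)|\le CK\rho\rho_*\qquad(\rho_*\le\rho\le2C_2\eta).
\]
Take $\rho=y-x\ge c\theta$. By \eqref{eq:sel1}, \eqref{eq:sel2} and Proposition~\ref{p:exp}(a,b),
\[
cK\rho^2\le CK\rho\rho_*+C\Big(\eta^2\log L+\frac z{n\eta}\Big)+\frac C\theta\Big(\eta^3+\frac zn\Big).
\]
The first term on the right is absorbed by the left side. Multiplying by $\theta\le2\eta$ and using $K\ge cL$ gives $L\theta^3\le C(\theta\eta^2\log L+\eta^3+z/n)$. Young's inequality now gives the claim. The uniform statement extends from the grid to the bulk by monotonicity of $\widetilde A_e$ and the Lipschitz bound on $\bar u_e$.

(b) Consider the left zone. Let $t_0$ be a grid point with $\pm u_e(t_0)\ge\theta=\eta/L$. Put $Y=1/(t_0+\eta)\ge L^7/2$. By Proposition~\ref{p:exp}(a,c) and \eqref{eq:sel2},
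\begin{equation}\label{eq:bd}
\pm\PP_n[-m;s=0,\,t\in[x,y)]\le C\eta^2L^2.
\end{equation}
For all $t\in[x,y)$, \eqref{eq:pert} and \eqref{eq:sel1} give $\pm\{\widehat P_e(0,t)-P_e(0,t)\}\ge2\theta/5$. Hence $\pm(-m)\ge\pm f_\pm$ for the deterministic functions
\[
f_\pm=\one\{a=g\}-\frac{\chi}{\max(P_e\pm\theta/4,\ \theta/8)}.
\]
On $[x,y)$ the maximum is attained by its first argument. It follows that
\[
\pm\PP[f_\pm;s=0,\,t\in[x,y)]\ge c\theta^2Y.
\]
Also $|f_\pm|\le C/\theta$ and $\PP[f_\pm^2;s=0,\,t\in\cN]\le C\int_\cN(t+\theta)^{-1}dt\le C\eta LY$. By \eqref{eq:bern} and \eqref{eq:logn}, the left side of \eqref{eq:bd} is at least $\eta^2(cYL^{-2}-CL\sqrt Y-CL^2)$. Since $Y\ge L^7/2$, this contradicts \eqref{eq:bd}. Monotonicity extends the bound from the grid to the zone.

In the right zone, use the intervals $(s,1]$ with $s\in[x,y)$. Both $\iota$ and the sign of $u_e(I)$ are reversed, and the argument is otherwise unchanged.
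\end{proof}

\section{The averaged error}\label{app:avg}

\subsection{The information operator}

Let $\mathbb H$ be the space of $\mathbb R^{\mathcal V}$-valued functions $w\in L^2(\mu)$ with $w(0)=0$, and let $|w|_2$ be its norm. The Fisher information form is
\[
Q(w,v)=\sum_{a,b}\int\frac{\dot P_{ab}[w]\,\dot P_{ab}[v]}{P_{ab}}\,d\nu_a.
\]
Let $v^{e,x}$ equal $\one_{[x,1]}$ in coordinate $e$ and zero in the other coordinates. Then $\dot P_{ab}[v^{e,x}]=P_{ab}\psi^0_x$.

\begin{proposition}\label{p:info}
The functionals $Q(\cdot,v^{e,x})$, for $e\in\mathcal V$ and dyadic $x\in(0,1)$, are bounded on $\mathbb H$. Their linear span is dense in the dual of $\mathbb H$.
\end{proposition}

\begin{proof}
Put $U_w=|w(s)|+|w(t)|+\ell^{-1}\int_I|w|$. The definition of $\dot\bP$ gives $|\dot P_{ab}[w]|\le CU_w\ell^{(d-1)_+}$ and $\dot P_e[w]=w_e(I)+O(\ell U_w)$. By the Hardy--Littlewood maximal inequality, $U_w$ has norm at most $C|w|_2$ in $L^2(\mu\otimes\mu)$. Let $v$ be a step function that is constant near $0$ and near $1$. Then \eqref{eq:p} gives
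\begin{equation}\label{eq:Q}
Q(w,v)=\sum_e\int w_e\Psi_e\,d\mu_e+O(|w|_2|v|_2),\qquad\Psi_e(t)=\int\frac{v_e(t)-v_e(s)}{|t-s|}\,\mu_e(ds).
\end{equation}
The $\Psi_e$ have only logarithmic singularities, so the functionals are bounded.

For density, suppose that all the functionals vanish at $w$. We must show that $w=0$. Take a small dyadic $\epsilon$, and divide $(0,1)$ into cells of length $\epsilon^2$. Let $v_e$ equal $0$ on $[0,\epsilon)$ and $w_e(1)$ on $[1-\epsilon,1]$. On each remaining (inner) cell, let $v_e$ be the $\mu_e$-average of $w_e$. Then $|w-v|_2\to0$ as $\epsilon\to0$, and $Q(w,v)=0$. We claim that
\begin{equation}\label{eq:Qzv}
|Q(w-v,v)|\le C|w-v|_2|v|_2,
\end{equation}
with $C$ independent of $\epsilon$.

The function $w_e-v_e$ vanishes at $0$ and $1$ and has mean zero on inner cells. In \eqref{eq:Q} we may therefore subtract a constant from $\Psi_e$ on each inner cell $J$. For $t\in J$, there are three contributions to $\Psi_e(t)$.
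\begin{itemize}
\item A neighbouring cell $J'$ contributes at most $C(|v_J|+|v_{J'}|)\log\{2\epsilon^2/\operatorname{dist}(t,\partial J)\}$.
\item The contribution of the other cells varies over $J$ by at most
\[
C\int_{|s-t|>\epsilon^2}\{|v(t)|+|v(s)|\}\,\epsilon^2|s-t|^{-2}\,ds.
\]
\item The contribution of the two atoms varies over $J$ by at most $C\{|v(t)|+|v(1)|\}$.
\end{itemize}
Each bound has $L^2$ norm at most $C|v|_2$, the second by Young's convolution inequality. On $(0,\epsilon)$ we have $|\Psi_e(t)|\le C\int_\epsilon^1|v(s)|(s-t)^{-1}ds+C|v(1)|$. On $(1-\epsilon,1)$ we have $|\Psi_e(t)|\le C\int_0^{1-\epsilon}\{|v(s)|+|v(1)|\}(t-s)^{-1}ds+C|v(1)|$. Hilbert's integral inequality bounds both by $C|v|_2$ in $L^2$. This proves \eqref{eq:Qzv}.

It follows that $Q(v,v)=-Q(w-v,v)\to0$. Along a subsequence $v\to w$ almost everywhere. By Fatou's lemma and (A3), $\dot\bP[w](s,t)=0$ for $\mu\otimes\mu$-almost all $(s,t)$ with $0<t-s\le\epsilon_0$. With $\mathbf M(t)=\bP(0,t)$, we have $\mathbf M(s)\dot\bP[w](s,t)\mathbf M(t)^{-1}=\mathbf E(t)-\mathbf E(s)$, where
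\[
\mathbf E(t)=(\mathbf M\mathbf w\mathbf M^{-1})(t)+\int_0^t\mathbf M(\mathbf w\boldsymbol\alpha-\boldsymbol\alpha\mathbf w)\mathbf M^{-1}.
\]
So $\mathbf E$ is $\mu$-almost everywhere equal to $\mathbf E(0)=0$. Gr\"onwall's inequality gives $w=0$.
\end{proof}

\subsection{Population equations}

Partition the bulk into \emph{cells} $J=[x,y)$ of equal length $r\asymp\ell_1^2L/\eta$. Note that $r/\eta$ is of the order of a fixed power of $L$.

\begin{proposition}\label{p:pop}
On $\Omega_\eta$, for every cell $[x,y)$ and every grid point $x'$ in the bulk,
\[
|\PP[\psi_y-\psi_x;\ell\ge\ell_0]|\le Cr\eta/L,\qquad|\PP[\psi_{x'};\ell\ge\ell_0]|\le C\eta/L.
\]
\end{proposition}

\begin{proof}
A window in the bulk has $\widetilde A_e$-mass at least $\eta$. By Proposition~\ref{p:exp}(a) it contains a jump point at which $D^+\le C\eta^2L$. At that point $|D^\circ|\le C\eta^2L$, by \eqref{eq:kkt}. Proposition~\ref{p:exp}(b) and \eqref{eq:bern} then give $|D^\circ|\le C\eta^2L^7$ throughout the bulk. It therefore suffices to show that
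\begin{equation}\label{eq:repl}
|(\PP_n-\PP)[\psi_y-\psi_x;\ell\ge\ell_0]|\le C(\eta\rho/L+\ell_1^2).
\end{equation}
Here $\rho=r$ for a cell. For the second claim, take $x=x'$, $y=\infty$, $\psi_\infty=0$ and $\rho=1$.

On $\ell_0\le\ell<\ell_1$, the bound $|\psi_x|\le C\ell^{-\min(d,1)}$ and \eqref{eq:rule} give a contribution $O(\ell_1^2)$.

On $\ell\ge\ell_1$, write $\psi_y-\psi_x=f^0+f$. For intervals containing exactly one of $x,y$, let $f^0=\psi^0_y-\psi^0_x$. For intervals containing both, take $f^0$ from Proposition~\ref{p:score}(c) with $x_0=x$ and $y_0=y$. Almost surely $x$ is not a visit time, so this is allowed. The deterministic functions in $f^0$ are centred, are bounded by $C/\eta$, and have second moment at most $C\rho L^7$. By \eqref{eq:bern} and \eqref{eq:logn}, they contribute at most
\[
C\big(\sqrt{\rho\eta^3L^8}+\eta^2L\big)\le C(\eta\rho/L+\eta^2L^9).
\]

For $f$ on $\ell\ge\ell_2$, all denominators are at least $cL^{-8H}$. Proposition~\ref{p:box} applies with $F=CL^{16H}$ on the first type of interval and $F=C\rho L^{16H}$ on the second. The contribution is $O(\eta\rho L^{16H-\gamma})$.

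For $f$ on $\ell_1\le\ell<\ell_2$, the part $\iota(m-m^0)$ contributes $O(\eta\rho L^{1-\gamma})$, by Proposition~\ref{p:box} with $F=C\chi\ell^{-2}$. The rest is at most $C\eta\beta$ on the first type and $C\rho\eta\beta/\ell$ on the second. No such interval is anchored, so this envelope has mean at most $C\eta\rho\ell_2$. Rule \eqref{eq:rule} completes the proof of \eqref{eq:repl}.
\end{proof}

\subsection{Bound in terms of the signed areas}

Let $\|\cdot\|$ be the $L^2$ norm with respect to any measure of mass at most one on $\Omega_\eta$. A point mass is allowed. Put $N=\sup_t\|\,|u(t)|\,\|+\eta/L$.

\begin{proposition}\label{p:avg}
Let $\phi$ be a bounded linear functional on $\mathbb H$, and let $\epsilon>0$. There is a constant $C_\epsilon$ such that, for all small $\eta$ and every $e$,
\[
\sup_{t\in\text{bulk}}\|\bar u_e(t)\|+\|u_e(1)\|+\|\phi(u)\|\le\epsilon N+C_\epsilon(\|S\|+\eta/L).
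\]
\end{proposition}

\begin{proof}
\emph{Step 1: fixed functionals.} On $\ell\ge\ell_0$ we have $\sum_bP_{ab}\psi_x=-\sum_b(\widehat P_{ab}-P_{ab})\psi_x$. By Proposition~\ref{p:score}(a), replacing $\psi_x$ by $\psi_x^0$ on the right costs $O(\eta^2/\ell^2)$. We also have $|\psi_x^0|\le C/\ell$ and $\dot\bP[u]=O(\eta)$. For fixed dyadic $x$, \eqref{eq:lin} and Proposition~\ref{p:pop} therefore give
\[
|Q(u,v^{e,x})|\le|\PP[\psi_x;\ell\ge\ell_0]|+C_x(\eta^2L+S)\le C_x(\eta/L+S).
\]
By Proposition~\ref{p:info}, a compact set $\mathcal K$ of functionals can be approximated uniformly by bounded linear combinations of finitely many $Q(\cdot,v^{e,x})$. So for each $\epsilon'>0$,
\begin{equation}\label{eq:weak}
\sup_{\phi'\in\mathcal K}\|\phi'(u)\|\le\epsilon'N+C_{\epsilon',\mathcal K}(\|S\|+\eta/L).
\end{equation}
This covers $\phi(u)$ and $u_e(1)$.

\emph{Step 2: an equation for each cell.} Let $J$ be a cell with centre $t_J$. Write $\omega=\omega(t_J)$, and let $u_J$ be the $\mu_e$-average of $u_e$ over $J$. We evaluate the first expression in Proposition~\ref{p:pop}, using $\|U\|\le CN+\eta^2/\ell$.

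Intervals containing both ends of $J$ satisfy
\[
\Big|\sum_bP_{ab}(\psi_y-\psi_x)\Big|\le\sum_b|\widehat P_{ab}-P_{ab}|\,|\psi_y-\psi_x|\le CrU/\ell.
\]
They contribute at most $CrN\log(1/\omega)$ in norm. For the other intervals, use Proposition~\ref{p:score}(b) and \eqref{eq:p}. Their remainders contribute at most $C(rN+\eta^2L)$. Adding the short intervals to their main term costs $O(\eta^2)$. Hence
\[
\Big\|\int_J\int_{J^c}\frac{u_e(t)-u_e(s)}{|t-s|}\,\mu_e(ds)\,\mu_e(dt)\Big\|\le CrN\omega^{-1/2}.
\]
The part with $|s-t_J|\le r$ is $O(rN)$ in norm. In the remaining part, replacing $|t-s|$ by $|t_J-s|$ also costs $O(rN)$. With $\kappa(ds)=\one\{|s-t_J|>r\}\,\mu_e(ds)/|s-t_J|$, we obtain
\begin{equation}\label{eq:cell}
\Big\|\int\{u_J-u_e(s)\}\,\kappa(ds)\Big\|\le CN\omega^{-1/2}.
\end{equation}

\emph{Step 3: maximum principle.} Let $\Pi u$ equal $u_J$ on each cell $J$, equal $0$ on the left zone, and equal $u_e(1)$ on the right zone. Put $M=\sup_t\|\Pi u(t)\|$. Fix a small $r_0$. Let $\kappa'$ be the restriction of $\kappa$ to $\{0<s<1,\ |s-t_J|\le r_0\}$, and put $\kappa''=\kappa-\kappa'$. The mass of $\kappa''$ satisfies $|\kappa''|\ge c\{\log(1/r_0)+1/\omega\}$. We claim that
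\begin{equation}\label{eq:proj}
\Big\|\int(u_e-\Pi u)\,d\kappa'\Big\|\le CN\omega^{-1/2}.
\end{equation}
On a full cell, $u_e-\Pi u$ has mean zero and the kernel varies by at most $Cr/|s-t_J|^2$. These errors sum to $O(N)$. At most four cells are cut, and each has bounded $\kappa'$-mass. On the zones, $|u_e-\Pi u|\le2\eta/L\le2N$ by Proposition~\ref{p:loc}(b). The $\kappa'$-mass of the zones is bounded if $\omega\ge2\omega_0$, and is at most $CL\le C\omega^{-1/2}$ otherwise. This proves \eqref{eq:proj}.

Suppose that $M>\|u_e(1)\|$, and choose a cell with $\|u_J\|=M$. Let
\[
\phi_t(u)=\int_{0<s<1,\ |s-t|>r_0}\frac{u_e(s)}{|s-t|}\,\mu_e(ds).
\]
By \eqref{eq:cell} and \eqref{eq:proj},
\[
(|\kappa'|+|\kappa''|)M\le|\kappa'|M+\|\phi_{t_J}(u)\|+|\kappa''|\,\|u_e(1)\|+CN\omega^{-1/2}.
\]
Cancel $|\kappa'|M$ and divide by $|\kappa''|$. Since $\log(1/r_0)+1/\omega\ge2\{\log(1/r_0)/\omega\}^{1/2}$, we get
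\[
M\le\|u_e(1)\|+C\sup_t\|\phi_t(u)\|+\frac{CN}{\sqrt{\log(1/r_0)}}.
\]
This also holds if $M=\|u_e(1)\|$. The set $\{\phi_t:0\le t\le1\}$ is compact. Choose $r_0$ small, and then $\epsilon'$ small in \eqref{eq:weak}. This gives the asserted bound for $M$.

Finally, $\bar u_e(t)$ is a weighted average of $u_e$. The part with $|s-t|\le r$ has relative weight $O(\log L/L)$. On the rest, replace $u_e$ by $\Pi u$ as in \eqref{eq:proj}. This gives $\|\bar u_e(t)\|\le M+CN\log L/L+C\eta/L$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{app:main}

Integration by parts and the Lipschitz bound on $\bar u$ show that $\int\bar u_{e'}\,du_e=O(\eta^2/\ell_1)$ over any subinterval of the bulk. The zones contribute $O(\eta\omega_0)$ to the areas. Therefore
\begin{equation}\label{eq:area}
S\le\max_{e\ne e'}\ \sup_{t\in\text{bulk}}\Big|\int_{(\omega_0,t]}(u_{e'}-\bar u_{e'})\,du_e\Big|+C\eta/L.
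\end{equation}

\subsection{The uniform rate}

Put $\epsilon_\eta=\{1/L+1/(n\eta^3)\}^{1/3}$. Since $\log n\le3L+n\eta^3$, Proposition~\ref{p:loc}(a) gives $|u-\bar u|\le C\eta\epsilon_\eta$ throughout the bulk on $\Omega_\eta$. By \eqref{eq:area}, $S\le C\eta\epsilon_\eta$ as well. Apply Proposition~\ref{p:avg} with a point mass, so that $N\le2\eta$. Together with Proposition~\ref{p:loc}(b), this yields
\[
\sup|u|\le C\epsilon\eta+C_\epsilon'\,\eta\epsilon_\eta\qquad\text{on }\Omega_\eta.
\]
Choose $\epsilon$ small, then $\eta_*$ small and $C_0$ large. The right side is then at most $\eta/2$ whenever $C_0n^{-1/3}\le\eta\le\eta_*$.

Consider the $O(\log n)$ values $\eta=2^jC_0n^{-1/3}$ in this range. By consistency, $\Omega_\eta$ holds for the largest of them with probability tending to one. Halving $\eta$ repeatedly loses probability at most $n^{-2}$ at each step. So $\Pr(\Omega_\eta)\to1$ for $\eta=C_0n^{-1/3}$, and Proposition~\ref{p:pert} gives part (i).

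We keep this value of $\eta$ from now on. Then $L\sim\frac13\log n$ and $\eta/L=o(\delta)$. By Proposition~\ref{p:loc}(a), for every $p$,
\begin{equation}\label{eq:mom}
\sup_{t\in\text{bulk}}E\big[|u(t)-\bar u(t)|^p;\Omega_\eta\big]\le C_p\delta^p.
\end{equation}

\subsection{The local limit}

Fix $t\in(0,1)$ and $e=(g,h)$. Write $\alpha=\alpha_e(t)$ and $K=K(t)$, so that
\[
K\sim\frac{2q_g(t)}{3\alpha}\log n,\qquad\frac1{nK\delta^3}\to\sigma^2=\frac{3\alpha}{2q_g(t)}.
\]
Define
\[
\xi_n(v)=\frac{\widetilde A_e(t+\delta v)-A_e(t)-\bar u_e(t)}{\delta},\qquad W_n(v)=\frac{W(t+\delta v)-W(t)}{K\delta^2}.
\]
The function $\xi_n$ is non-decreasing. By \eqref{eq:mom} and the Lipschitz bound on $\bar u_e$, the moments of $\xi_n(v)-\alpha v$ on $\Omega_\eta$ are asymptotically bounded by constants that do not depend on $v$ or $t$.

\emph{The noise.} The process $W_n$ is a sum of independent centred terms of size $O(\delta/\ell_1)=o(1)$. By (A2), different intervals of the same subject give uncorrelated terms. By \eqref{eq:p}, the covariance of $W_n$ tends to that of $\sigma\mathbb W$.

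For $e\ne e'$, the corresponding functions $m^0$ satisfy $|\sum_bP_{ab}m_e^0m^0_{e'}|\le1$. So the covariance between different transitions is $O(\delta/n)/(K\delta^2)^2=O(1/K)$. For different times, only intervals with an endpoint near each of the two times contribute, and the covariance is smaller still. Tightness follows from \eqref{eq:bern} on short subwindows. By Lindeberg's theorem, the processes $W_n$ for different $(e,t)$ converge jointly, uniformly on compact sets, to independent processes $\sigma\mathbb W$.

\emph{The short intervals.} Fix $\lambda$, and consider the exceptional intervals that meet $[t-\lambda\delta,t+\lambda\delta]$. Their expected number is $O(1)$. The expected number with $d\ge2$ is $O(n\eta^4)=o(1)$. The expected number with $\ell<\epsilon\eta$ is at most $C\epsilon^3+o(1)$.

Apply \eqref{eq:mom} at finitely many points with spacing a small multiple of $\eta$, and use monotonicity. This shows that $u$ oscillates by $o_P(\eta)$ on $[t-2\ell_0,t+2\ell_0]$. By \eqref{eq:pert}, the remaining exceptional intervals then have $\widehat P_{ab}\ge c\epsilon\eta$ with probability tending to one. Hence, uniformly on $[t-\lambda\delta,t+\lambda\delta]$,
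\[
D^+=O_P\{1/(n\eta)\}=O_P(\eta^2).
\]

\emph{Identification.} Since $\eta^2\log L=o(K\delta^2)$, Proposition~\ref{p:exp}(b) gives, uniformly on compact sets,
\[
\frac{D(t+\delta v)}{K\delta^2}=\Gamma_n+\int_0^v\xi_n-\tfrac12\alpha v^2+W_n(v)+o_P(1),\qquad\Gamma_n=\frac{D^\circ(t)}{K\delta^2}.
\]
For large $\lambda$, the function $\xi_n$ has a jump in $[-\lambda,\lambda]$ with probability close to one. The left side vanishes there, so $\Gamma_n$ is tight.

Take any joint subsequential limit $(\Gamma,\xi,\sigma\mathbb W)$, where monotone functions converge at continuity points. The visit times become dense, and every point of increase of $\xi$ is a limit of jump points. So \eqref{eq:kkt} gives
\[
\Gamma+\int_0^v\xi\ \le\ \tfrac12\alpha v^2-\sigma\mathbb W(v),
\]
with equality on the support of $d\xi$. The moment bounds give $\xi(\pm\infty)=\pm\infty$. Thus the left side is convex, touches the right side arbitrarily far out in both directions, and is linear between touching points. It is therefore the greatest convex minorant of the right side.

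This determines the limit. The processes $\xi$ for different $(e,t)$ are independent. We use the following standard facts about this minorant \cite{GW,GW01}: its slope is almost surely continuous at any fixed point, and $\xi(0)$ is distributed as $(4\alpha\sigma^2)^{1/3}Z$, with $Z$ Chernoff and symmetric. As $4\alpha\sigma^2=6\alpha^2/q_g(t)$, we have shown that, jointly in $(e,t)$,
\begin{equation}\label{eq:loclim}
\delta^{-1}\{u_e(t)-\bar u_e(t)\}\xrightarrow{d}\Xi_e(t).
\end{equation}

\subsection{The signed areas}

Let $\|Y\|=E[Y^2;\Omega_\eta]^{1/2}$. We show that $\|S\|=o(\delta)$. Fix $e\ne e'$ and an integer $\lambda$, and put
\[
Y_n(t)=\delta^{-2}\int_{(t,t+\lambda\delta]}(u_{e'}-\bar u_{e'})\,du_e.
\]
By Fubini's theorem, the integral in \eqref{eq:area} is at most $(\delta/\lambda)\int_{\text{bulk}}|Y_n(t)|\,dt+O(\eta^2)$ in modulus, for large $n$. By monotonicity and \eqref{eq:mom}, all moments of $Y_n(t)$ on $\Omega_\eta$ are bounded uniformly in $n$ and $t$.

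For fixed $t$, let $\zeta_e(v)=\xi_e(v)-\alpha_e(t)v$, where $\xi_e$ is the local limit for transition $e$. The processes $\zeta_e$ and $\zeta_{e'}$ are independent and have no fixed discontinuities. Almost surely they have no common jumps, so the Stieltjes integral is continuous at the limit. Thus $Y_n(t)$ converges in distribution, and with all moments, to $\int_0^\lambda\zeta_{e'}\,d\zeta_e$.

Each $\zeta$ is a shift-equivariant function of the increments of a Brownian motion. It is therefore stationary and mixing. It has mean zero and finite moments, so the autocovariance $k$ of $\zeta_{e'}$ tends to zero at infinity. The total variation of $\zeta_e$ on a unit interval has finite second moment. By independence,
\[
E\Big(\int_0^\lambda\zeta_{e'}\,d\zeta_e\Big)^2=E\iint k(v-v')\,d\zeta_e(v)\,d\zeta_e(v')\le C\sum_{i,j\le\lambda}\ \sup_{|v|\ge|i-j|-1}|k(v)|=o(\lambda^2).
\]
The left side is also at most $C\lambda^2$ uniformly in $t$. Apply Minkowski's inequality and dominated convergence in $t$, first as $n\to\infty$ and then as $\lambda\to\infty$. This gives $\|S\|=o(\delta)$.

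\subsection{Conclusion}

By \eqref{eq:mom} and Proposition~\ref{p:loc}(b),
\[
N\le C\max_e\Big(\sup_{\text{bulk}}\|\bar u_e\|+\|u_e(1)\|\Big)+C\delta.
\]
Proposition~\ref{p:avg} with a small $\epsilon$ therefore gives $N=O(\delta)$. Applying it again with arbitrary $\epsilon$ shows that $\bar u(t)$, $u(1)$ and every fixed bounded functional $\phi(u)$ are $o_P(\delta)$.

With \eqref{eq:loclim}, this proves the first limit in (ii). In \eqref{eq:lin}, the remainder and the integral term of $\dot\bP[u]$ are $o_P(\delta)$, which proves the second limit. Finally, Proposition~\ref{p:pert} gives $B_e(1)\le C(\int_0^1|u|+\eta^2)=O_P(\delta)$, which proves (iii). \qed

\section{Consistency and the lower bound}\label{app:cons}

\begin{proof}[Proof of Proposition~\ref{p:cons}]
All events below have probability tending to one. Let $A^*$ be the step function that agrees with $A$ at the visit times. Gaps between visit times are at most $n^{-1/2}$, so $A^*$ is admissible.

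Comparing the products factor by factor gives $|P^*_{ab}-P_{ab}|\le Cn^{-1/2}\ell$ on observed intervals. The expected number of intervals with $d\ge2$ and $\ell<n^{-2/5}$ is $O(n^{-1/5})$. For the other intervals with $d\ge2$, apply \eqref{eq:pert} to $A^*$ with $\eta=Cn^{-1/2}$. It follows that $P^*_{ab}/P_{ab}\to1$ uniformly over the observed intervals. Hence
\begin{equation}\label{eq:basic}
\PP_n\log(\widehat P_{ab}/P_{ab})\ge-o_P(1).
\end{equation}

With loops, $\widehat A_+(1)$ is bounded by definition. Without loops, $\widehat P_{aa}\le\exp\{-\sum_h\widehat A_{ah}(I)\}$. By (A3), $(0,1]$ is covered by finitely many intervals, each of which lies inside an observed $a\to a$ interval for a positive fraction of subjects. Since $\PP|\log P_{ab}|<\infty$, \eqref{eq:basic} again bounds $\widehat A_+(1)$ by a constant.

As in \cite{vdG}, put $f=\log\{(\widehat P_{ab}+P_{ab})/(2P_{ab})\}$. By concavity, $\PP_nf\ge-o_P(1)$. On $\ell<\epsilon$, $|f|$ is at most the integrable function $\log(2/P_{ab})$. On $\ell\ge\epsilon$, $f$ is bounded and oscillates by at most $C_\epsilon\{V(J_1)+V(J_2)\}$ on a rectangle $J_1\times J_2$, and $V$ has bounded mass. The law of large numbers on a fixed fine grid of rectangles therefore gives $(\PP_n-\PP)f\to0$. By Pinsker's inequality, $\sum_{a,b}\int|\widehat P_{ab}-P_{ab}|^2\,d\nu_a\to0$ in probability.

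Every subsequence thus has a further subsequence along which, almost surely, $\widehat\bP(s,t)\to\bP(s,t)$ for $\mu\otimes\mu$-almost all $(s,t)$ with $0<t-s\le\epsilon_0$. Next we show that
\[
|\det\widehat\bP(s,t)|\le\exp\{-\widehat A_+(I)/2\}.
\]
Let $x_g=\sum_h\widehat\alpha^k_{gh}$. Without loops, each factor of the product is triangular after reordering the states, with diagonal entries $1-x_g$. With loops, $x_g\le\frac12$, so row $g$ has squared length at most $1-x_g$, and Hadamard's inequality applies. This proves the bound.

Since $\det\bP(s,t)=\exp\{-\sum_eA_e(I)\}$, we obtain $\limsup\widehat A_+(I)\le2\sum_eA_e(I)$ for almost all such intervals, including those with $s=0$ or $t=1$. So $\widehat A$ is asymptotically equicontinuous, and each of its limit points $A'$ is Lipschitz. By Duhamel's equation and integration by parts, $\widehat\bP$ converges to the product integral of $A'$. This product integral equals $\bP$ near the diagonal, and hence $A'=A$.
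\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
We use a local perturbation as in \cite{GK}. Add $v(x)=\frac12(\min\alpha_e)(\delta-|x-t|)_+$ to $A_e$, and call the resulting transition probabilities $P'$. Then $P'_{ab}\asymp P_{ab}$. Integration by parts in Duhamel's equation, as in \eqref{eq:duh}, gives
\[
|P'_{ab}-P_{ab}|\le CU_v\ell^{(d-1)_+},\qquad P'_{e'}-P_{e'}=\one\{e'=e\}\,v(I)+O(\ell U_v),
\]
with $U_v$ as in Proposition~\ref{p:info}. We have $|v(I)|\le C\min(\ell,\delta)$, and $v(I)=0$ unless an endpoint of $I$ is within $\delta$ of $t$. By the chain rule, the Kullback--Leibler divergence between the two samples is at most
\[
n\sum_{a,b}\int\frac{(P'_{ab}-P_{ab})^2}{P'_{ab}}\,d\nu_a\le Cn\Big(\delta\int_0^1\frac{\min(\ell,\delta)^2}{\ell}\,d\ell+\delta^3\Big)\le Cn\delta^3\log n=C.
\]
The two values of $A_e(t)$ differ by $c\delta$, so Le Cam's two-point inequality gives the result.
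\end{proof}

\end{document}
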